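\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Alb}{Alb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bs}{\bar\sigma}
\newcommand{\hT}{\widehat\Theta}
\newcommand{\hP}{\widehat\Phi}
\newcommand{\hJ}{\widehat J}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
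\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{\bf Third cohomology and a characterization\\ of generalized Kummer manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an irreducible holomorphic symplectic manifold of any dimension with $b_2\geq 7$ and $b_3\neq 0$ is a deformation of a generalized Kummer variety. In particular, two Betti numbers determine this deformation type, and $b_3$ vanishes whenever $b_2\geq 8$. The proof starts from a Lagrangian fibration, provided by the recent solution of the SYZ conjecture, and recovers the abelian surface from the third cohomology group.
\end{abstract}

\section{Introduction}

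\emph{Irreducible holomorphic symplectic (IHS) manifolds} are one of the three building blocks of compact K\"ahler manifolds with trivial first Chern class \cite{Beauville}. The known ones are deformations of Hilbert schemes of K3 surfaces, of generalized Kummer varieties $K_n(A)$, or of two examples of O'Grady. A central question is how far cohomology determines an IHS manifold. In dimension four, Guan \cite{Guan} bounded the Betti numbers, and Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV} characterized the $K3^{[2]}$-type by its integral cohomology ring.

Among the known examples, only those of Kummer type have odd cohomology; they satisfy $b_2=7$ and $b_3=8$. Kapfer and Menet \cite{KM} computed the integral cohomology of $K_2(A)$. They identified $H^3(K_2(A),\Z)$ with $H^1(A,\Z)\oplus H^3(A,\Z)$ and used this to classify symplectic involutions. O'Grady \cite{OGrady} related the third cohomology of manifolds of Kummer type to the Kuga--Satake construction, and Voisin \cite{Voisin} extended this relation to all IHS manifolds with $b_3\neq0$. A conjecture of Green, Kim, Laza and Robles \cite{GKLR} predicts that such manifolds have $b_2\leq 7$, see \cite{KL}.

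We prove that, from $b_2=7$ on, the third cohomology always comes from an abelian surface.

\begin{theorem}\label{main}
Let $X$ be an IHS manifold of dimension $2n$ with $b_2(X)\geq 7$ and $b_3(X)\neq 0$. Then $X$ is deformation equivalent to a generalized Kummer variety $K_n(A)$.
\end{theorem}

\begin{corollary}
An IHS manifold of dimension at least four is of Kummer type if and only if $b_2=7$ and $b_3=8$. Every IHS manifold with $b_2\geq 8$ has $b_3=0$.
\end{corollary}

Nothing is assumed about the Beauville--Bogomolov lattice, the Fujiki constant or the cup product. Smoothness is necessary: the quotient of $K_2(A)$ by a translation of order three is a singular symplectic orbifold with the same $b_2$ and $b_3$. We do not treat the range $b_2\leq 6$, where no IHS manifold is known.

The proof relies on several recent preprints. The SYZ theorem \cite{SYZ} and the theorem on bases \cite{Base} are used only to deform $X$ to a manifold with a Lagrangian fibration over $\PP^n$. The results we need from \cite{KV} and \cite{dCKS} are stated in Section~\ref{recallfib}. There are then three main steps.
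\begin{itemize}
\item \textbf{Proposition \ref{quadratic}} regards a class in $H^{2,1}(X)$ as a first order deformation of the cotangent bundle and computes its square.
\item \textbf{Theorem \ref{diagonal}} concerns a matrix of one-forms that this class defines on a finite cover of the space of lines in $\PP^n$. It states that the matrix is diagonal in a flat frame.
\item \textbf{Theorem \ref{surface}} shows that the eigenvalues come from an abelian surface $A$, and that $\PP^n$ is a complete linear system on $A$.
\end{itemize}

Several ideas are borrowed. The first step uses the tensor calculus of Rozansky--Witten theory \cite{Kapranov} together with the Hodge--Riemann relations, as is done for Chern classes in \cite{Jiang} and \cite{BS}. The passage to the base rests on the perverse--Hodge symmetry conjectured by Shen and Yin \cite{SY2} and proved by Schnell \cite{Schnell}. Recovering a surface from a Lagrangian fibration goes back to the work of Markushevich \cite{Markushevich} and Sawon \cite{Sawon} on fibrations by Jacobians. The fibration we find is Debarre's \cite{Debarre}.

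Section \ref{SecIdentity} proves the quadratic identity. Section \ref{SecFib} collects what we need on Lagrangian fibrations and their restrictions to lines. We construct the one-forms in Section \ref{SecForms} and diagonalize them in Section \ref{SecDiag}. The proof of Theorem \ref{main} is completed in Section \ref{SecProof}.

\section{A quadratic identity in the third cohomology}\label{SecIdentity}

In this section, $X$ is an IHS manifold of dimension $2n$ with $b_2\geq 6$ and $b_3\neq0$. In particular $n\geq2$.

\begin{notation}\label{classes}
We write $(\cdot,\cdot)$ for the Beauville--Bogomolov form and $\sigma$ for a symplectic form with $(\sigma,\bs)=1$. We fix real isotropic classes $\ell,m\in H^{1,1}(X)$ with $(\ell,m)=1$, some positive combination of which is K\"ahler. We also fix an isotropic class $x\in H^{1,1}(X)$, orthogonal to $\ell$ and $m$, such that $x':=-\bar x$ satisfies $(x,x')=1$. The span $W$ of $\sigma,\bs,\ell,m,x,x'$ is defined over $\R$ and has signature $(3,3)$.
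\end{notation}

Put $E=\Omega^1_X[-1]$, so that $H^*(X,\C)=H^*(X,\Sym E)$. Signs follow the Koszul rule for the total degree. Let $\Lambda$ be the contraction with the Poisson bivector, normalized by $\Lambda\sigma=n$. It defines a symmetric form $\{a,b\}=\Lambda(ab)$ on $E$. A class $\beta\in H^{2,q}(X)$ gives a self-adjoint element
$$\widehat\beta\in H^q(X,\mathcal{E}nd\,E),\qquad \widehat\beta a=\Lambda(\beta a)-\Lambda(\beta)a .$$
Traces in this section are supertraces, so $\tr\id=-2n$, $\tr\widehat\beta=2\Lambda\beta$ and $\widehat\sigma=-\id$. We set $[\beta,\beta']=\frac12\tr(\widehat\beta\widehat\beta')\in\C[\bs]$. Then $[\sigma,\beta]=-\Lambda\beta$, and $[\beta,ab]=\{a,\widehat\beta b\}$ for $\beta$ even.

\begin{proposition}\label{quadratic}
After exchanging $x$ and $x'$ if necessary, there is a class $\Theta\in H^{2,1}(X)$ such that
$$\hT m=\hT x=0,\qquad \hT\circ\hT=x\{m,\cdot\}-m\{x,\cdot\}\quad\text{in } H^2(X,\mathcal{E}nd\,E).$$
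It is a vector of weight $(\frac12,\frac12,\frac12)$, with respect to $(\sigma,m,x)$, in a half-spin representation of $\Spin(W)$ that is defined over $\R$.
\end{proposition}

\subsection{Recall on the symmetries of the cohomology}

By \cite{LL} and \cite{Verbitsky1}, the Lie algebra $\mathfrak{so}(H^2(X))$ acts on $H^*(X)$ by derivations, and this action induces the Hodge structure. Let $M_{y,z}$ be its element $w\mapsto (z,w)y-(y,w)z$. There are commuting operators $\Lambda_y$ of degree $-2$, depending linearly and equivariantly on $y\in H^2(X)$, such that
\begin{equation}\label{LLV}
\Lambda_y(z\alpha)=z\Lambda_y\alpha+(y,z)\left(n-\tfrac d2\right)\alpha+M_{y,z}\alpha
\qquad(z\in H^2(X),\ \alpha\in H^d(X)).
\end{equation}
Here $\Lambda_{\bs}=\Lambda$, and $\Lambda_\sigma$ is the dual Lefschetz operator of $\bs$. In particular $\widehat\beta z=M_{\bs,z}\beta$ for $z\in H^{1,1}(X)$.

To prove the proposition we may replace $(\ell,m)$ by $(t\ell,m/t)$, and so assume that $\ell+m$ is the class of a hyperk\"ahler metric. For a tensor bundle $\mathcal E$, the second complex structure followed by conjugation acts on $\mathcal E$-valued $(0,q)$-forms. By \cite{Verbitsky2} it commutes with the Laplacian. It therefore defines an antilinear operator $j$ on $H^*(X,\mathcal E)$, compatible with products and contractions, and the Hodge--Riemann relations hold for $\bs$ and $j$. We need the following two cases: the Hermitian form $\tr(\alpha\circ j\alpha')/\bs^q$ is definite on $H^1$ of the traceless self-adjoint endomorphisms, and on $H^2$ of the skew-adjoint ones. All these classes are primitive, since the two bundles have no sections.

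On $H^*(X)$, the operator $j$ is conjugation composed with an element of $\Spin(W_\R)$. It satisfies
$$j^2=(-1)^{\deg},\qquad j\sigma=\sigma,\qquad j\bs=\bs,\qquad j\ell=-m,\qquad jx=-x'.$$

\subsection{Proof of Proposition \ref{quadratic}}

Since $h^{3,0}=0$, the operator $M_{\sigma,\bs}$ has eigenvalues $\pm\frac12$ on $H^3(X)$. So $H^3(X,\R)$ is a sum of half-spin representations of $\Spin(W_\R)\cong\SL_4(\R)$. Let $\mathbb S\cong\C^4$ be the complexification of one of them; it is stable under $j$. After exchanging $x$ and $x'$ if necessary, it contains a vector $\Theta$ of weight $(\frac12,\frac12,\frac12)$. Put $\Phi=j\Theta$. By weights, $\hT$ kills $m$ and $x$, and $\hP$ kills $\ell$ and $x'$.

We identify $\bigwedge^2\mathbb S$ with $W$ so that $\Theta\wedge\Phi=\sigma$. Let $u=\hT\ell$ and $v=\hP m$. Applying $M_{\bs,\ell}M_{\bs,m}$ to $\Theta\wedge\Phi$ gives $u\wedge v=-\bs$, and in the same way $\hT x'\wedge\hP x=-\bs$. By weights, $\hT x'=\lambda v$ for a scalar $\lambda$. Applying $j$ gives $\hP x=-\bar\lambda u$, so $|\lambda|=1$. Multiplying $\Theta$ by a phase, we may assume that
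$$\hT x'=v,\qquad \hP x=-u.$$

\emph{Step 1: the products of two classes.} Define an equivariant map $\Psi:W\otimes W\to H^4(X)$ by $\Psi(a\wedge b,y)=\Lambda_y(ab)$. The class $\Psi(\sigma,\sigma)$ has type $(4,0)$, so it equals $\kappa\sigma^2$ for some $\kappa$. Hence there is an invariant class $k$ with
\begin{equation}\label{Psi1}
\Psi(z,y)+\Psi(y,z)=2\kappa\,zy+2(z,y)k.
\end{equation}
The expression $\Lambda_{y'}\Psi(z,y)$ is equivariant, so it is a combination of $(y,y')z$, $(z,y)y'$ and $(z,y')y$. The three coefficients agree, because $\Lambda_{y''}\Lambda_{y'}\Psi(z,y)$ is symmetric in $y,y',y''$. Since $\Lambda\sigma^2=2(n-1)\sigma$, we get
\begin{equation}\label{Psi2}
\Lambda_{y'}\Psi(z,y)=(n-1)\kappa\big((y,y')z+(z,y)y'+(z,y')y\big).
\end{equation}
Put $J=\Psi(\sigma,\bs)=\Lambda(\Theta\Phi)$. Then $\hJ=\hT\hP-\hP\hT$ and $\tr(\hT\hP)=\Lambda J=2(n-1)\kappa\bs$. So $\kappa$ is real and non-zero.

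\emph{Step 2: associativity.} We have $\hJ\ell=-\hP u$, $\hJ m=\hT v$, $\hJ x=-\hT u$ and $\hJ x'=-\hP v$. As $u$, $\hT$ and $\hP$ are odd,
$$\{u,\hJ v\}=-\{\hT u,\hP v\}+\{\hP u,\hT v\}=-\{\hJ x,\hJ x'\}-\{\hJ\ell,\hJ m\}.$$
This says that $[J,w]=0$ for the class
$$w=uv+\tfrac12\big(\ell\cdot\hJ m+m\cdot\hJ\ell+x\cdot\hJ x'+x'\cdot\hJ x\big)\in H^{2,4}(X).$$
Now $\hJ z=-\Psi(z,\bs)$ for $z\in W^{1,1}$. By (\ref{LLV}) and (\ref{Psi2}),
$$\Lambda_\sigma(\ell\cdot\hJ m)=-J+\Psi(m,\ell)-(n-1)\kappa\,\ell m,$$
and likewise for the three other terms. Moreover $\Lambda_y(uv)=-\Psi(\bs,y)$. With (\ref{Psi1}) we obtain
\begin{equation}\label{w}
\Lambda w=-3\kappa\bs^2,\qquad \Lambda_\sigma w=-J-2\kappa\sigma\bs-(n-2)\kappa(\ell m+xx').
\end{equation}

\emph{Step 3: the square of $J$.} Let $c=2(n-1)\kappa/n$ and $J_0=J-c\sigma\bs$, so that $[J_0,\sigma]=0$. Assume $n\geq3$. The Lefschetz decomposition of $w$ with respect to $\bs$ gives $(n-2)[J_0,w]=\bs[J_0,\Lambda_\sigma w]$. By Step 2, we have $[J_0,w]=-3c\kappa\bs^3$. We also have $[J_0,\ell m]=[J_0,xx']=(c-\kappa)\bs^2$. So (\ref{w}) yields
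$$[J_0,J_0]=(n-2)\kappa(c+2\kappa)\bs^2 .$$
This holds for $n=2$ as well: there $\Theta\Phi\in\C\sigma^2\bs$, so $J_0=0$. In all cases,
$$[J,J]=[J_0,J_0]-nc^2\bs^2=-2\kappa^2\bs^2 .$$

\emph{Step 4: conclusion.} The trace is graded cyclic, so $[J,J]=\tr(\hT^2\hP^2)$. Consider the skew-adjoint classes $\alpha=\hT^2$ and $\alpha_0=x\{m,\cdot\}-m\{x,\cdot\}$, and the definite form $(\alpha|\alpha')=-\tr(\alpha\circ j\alpha')/\bs^2$. We have just shown that $(\alpha|\alpha)=2\kappa^2$. Directly, $(\alpha_0|\alpha_0)=2$ and
$$(\alpha|\alpha_0)\,\bs^2=2\{x',\hT^2\ell\}=-2\{x',\hJ x\}=2\kappa\bs^2 .$$
Hence $\alpha-\kappa\alpha_0$ has norm zero and vanishes. Rescaling $\Theta$ finishes the proof. \qed

\section{Lagrangian fibrations and lines in the base}\label{SecFib}

From now on, $X$ is as in Theorem \ref{main}. Cohomology has rational coefficients unless stated otherwise.

\subsection{Recall on Lagrangian fibrations}\label{recallfib}

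By Meyer's theorem, $H^2(X,\Z)$ contains a non-zero isotropic class. On a very general deformation where it is algebraic, this class or its opposite is nef. A nef isotropic line bundle is semiample \cite{SYZ}, so we get a Lagrangian fibration. It persists in every small deformation that keeps the class algebraic \cite{Mat3}. The base of a projective Lagrangian fibration is a projective space \cite{Base}. We may therefore assume that $X$ is projective, with a Lagrangian fibration
$$f:X\longrightarrow B=\PP^n ,$$
and that $X$ is very general among such manifolds of Picard number two.

We take $\ell=f^*c_1(\mathcal O(1))$ and $m\in\NS(X)_\Q$ in Notation \ref{classes}, and put $F=\NS(X)_\Q^\perp$. The Hodge group of $F$ is $\SO(F)$, so that of $H^*(X)$ is the image of $\Spin(F)$. Since $\dim F\geq5$,
\begin{equation}\label{big}
\text{every simple Hodge substructure of $H^3(X)$ has dimension at least $4$.}
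\end{equation}

Let $\Delta\subset B$ be the discriminant, $U$ its complement and $V=R^1f_*\Q|_U$. For $Y\subset B$ we write $X_Y=f^{-1}(Y)$. We use the following results.
\begin{itemize}
\item[(a)] The map $f$ is equidimensional, $\sigma$ vanishes on a resolution of each component of each fibre, and $R^if_*\mathcal O_X\cong\Omega^i_B$ \cite{Mat1,Mat2}. For $b\in U$, the image of $H^*(X)$ in $H^*(X_b)$ is generated by $m$ \cite{SY1}. In particular $V$ is a simple variation of Hodge structure.
\item[(b)] The class $\ell$ is primitive, and $f$ has no multiple fibres in codimension one \cite{KV}. As the Picard number is two, the preimage of each component of $\Delta$ is irreducible, hence reduced.
\item[(c)] By (b) and the classification in \cite{Mat2,HO,Kim}, the fibre over a general point $b$ of a component of $\Delta$ has the following form. Its singular locus $\Sigma_b$ is a disjoint union of abelian varieties of dimension $n-1$, and these sweep out a symplectic submanifold. Along $\Sigma_b$, the map $f$ is locally the product of a submersion and a plane curve singularity of type $A_1$, $A_2$, $A_3$ or $D_4$. So the local monodromy $t$ on $V$ does not have the eigenvalue $-1$. The fibre is covered by rational curves, parametrized by abelian varieties of dimension $n-1$. In type $A_1$ it is a cycle of $k$ components, glued along the $k$ components of $\Sigma_b$, and $t-1$ is $k$ times a primitive integral endomorphism of rank one. In the other types, $t$ has finite order and $\Sigma_b$ is connected.
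\item[(d)] A smooth family of connected commutative groups $G_b$, $b\in B$, acts on the fibres. The action on each fibre is algebraic with affine stabilizers, and the locus where the affine part of $G_b$ has dimension at least $\delta$ has codimension at least $\delta$ \cite{dCKS}. By smoothness, a circle subgroup of $G_b$ extends to a circle acting on the nearby fibres.
\end{itemize}

\subsection{Preliminary lemmas}

Let $L\subset B$ be a general line. By (a), we have $H^1(X_L)=0$ and $h^{2,0}(X_L)=1$. Let $V_\Z$ be the first integral homology group of a smooth fibre. A \emph{vanishing cycle} is an element of $V_\Z$ that dies in a general singular fibre.

\begin{lemma}\label{sections}
The vanishing cycles generate $V_\Z$. After a small deformation preserving the above assumptions, $X_L\to L$ has a section for general $L$.
\end{lemma}
\begin{proof}
Let $V'$ be the span of the vanishing cycles, and let $B'\subset B$ be the locus of smooth or general singular fibres. Its complement has codimension two. For every prime $p$, the Leray spectral sequence gives
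$$0\to H^1(X_{B'},\F_p)\to\operatorname{Hom}(V_\Z/V',\F_p)\to H^2(B',\F_p)\to H^2(X_{B'},\F_p).$$
The first group vanishes because $X$ is simply connected. The last map is injective because $\ell$ is primitive. So $V'=V_\Z$. The same sequence over $L$ now shows that there is $\gamma\in H_2(X_L,\Z)$ with $\ell\cdot\gamma=1$.

We may add to $\gamma$ any class of degree zero. These classes give a lattice of full rank in the dual of $F$, and their periods are dense in $\C$ since $\sigma$ is very general. So we may assume that $\epsilon=\int_\gamma\sigma$ is small. The deformation with period $\sigma-\epsilon\ell$ has the same Hodge structure on $\ell^\perp/\ell\cong F$. On it, $\gamma$ is a Hodge class of $X_L$, so the deformation is again projective of Picard number two. We lift $\gamma$ to Deligne cohomology and restrict it to the smooth fibres. This normal function takes values in the Albanese torsors of degree one, so it is a section.
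\end{proof}

\begin{lemma}\label{hyperplane}
Suppose that a component $\Delta_0$ of $\Delta$ is a hyperplane, and let $L_0$ be a general line in it. Let $\Sigma_{L_0}$ be the closure of the union of the $\Sigma_b$, for $b\in L_0$ general. Then the components of $\Sigma_{L_0}$ have irregularity zero.
\end{lemma}
\begin{proof}
We first check that the monodromy along $L_0$ fixes each component of $\Sigma_b$. Only type $A_1$ needs an argument. The monodromy acts dihedrally on the cycle, and transitively on its $k$ components. By specialization, $X_{L_0}\to L_0$ has a section, so a component of $X_b$ or of $\Sigma_b$ is fixed. Hence $k\leq2$, and the claim follows.

Thus each component of $\Sigma_{L_0}$ is fibred over $L_0$ in abelian varieties, and its irregularity is the dimension of their constant part $A'$. By the Lefschetz theorem, $A'$ is constant over $\Delta_0$. It then acts on a smooth projective model of the corresponding symplectic manifold over $\Delta_0$. Contracting $\sigma$ with a non-zero vector field of $A'$ would give a non-zero holomorphic one-form vanishing on the fibres. It would come from $\Delta_0\cong\PP^{n-1}$. So $A'=0$.
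\end{proof}

\begin{lemma}\label{components}
Let $b\in\Delta$ be such that the affine part of $G_b$ has dimension at most two. Let $\widetilde N$ be an equivariant resolution of a component $N$ of $X_b$. Then the kernel of the restriction to an orbit $H^1(\widetilde N)\to H^1(G_b)$ has dimension at most two.
\end{lemma}
\begin{proof}
The stabilizers are affine, so the image $A'$ of $G_b$ in $\Alb(\widetilde N)$ has dimension at least $n-2$. We may assume that $A'\neq\Alb(\widetilde N)$. The Albanese image is stable under $A'$ and is not one orbit, so it has dimension at least $n-1$. On the other hand, $N$ is uniruled by (c) and specialization. Hence the Albanese map defines a fibration $\widetilde N\to N'$ in rational curves, where $N'$ has dimension $n-1$ and is not uniruled. It suffices to show that $q(N')\leq n-1$.

A general curve of this fibration deforms in $X$ in an irreducible family $\mathcal M$ of rational curves of dimension at least $2n-2$ \cite{Ran}. These curves lie in singular fibres. The nearby ones contained in $X_b$ are fibres of $\widetilde N\to N'$. So $\mathcal M$ has dimension $2n-2$, dominates a component of $\Delta$, and is equidimensional over it at a general point of $N'$.

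We normalize and restrict to a general arc through $b$. Then a finite cover of $N'$ is a divisor in the special fibre of a degeneration of abelian varieties of dimension $n-1$. After a base change, compare this with a semistable Mumford model. A divisor that is not uniruled appears on every regular model, and the components of a Mumford model are uniruled unless the reduction is good. So $N'$ is dominated by an abelian variety of dimension $n-1$.
\end{proof}

\begin{lemma}\label{cone}
Let $B'$ be $B$ or a general plane in $B$. There is no point $b\in B'$ such that $V|_{B'}$ is generically a pull-back under the projection from $b$.
\end{lemma}
\begin{proof}
Otherwise $V$ is defined on a dense open cone with vertex $b$, which retracts into any small ball around $b$. So $IH^1(B',V)$ injects into $H^2(X_b)$. But $\sigma$ is a non-zero element of the first group, and its image in the second vanishes by (a) and strictness of weights.
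\end{proof}

\subsection{The Radon transform}

By the decomposition theorem \cite{Saito}, $Rf_*\Q=\bigoplus_{i=0}^{2n}P_i[-i]$, where the $P_i[n]$ are pure Hodge modules. We have $P_0=\Q$. The complex $P:=P_1$ is the sum of the intersection complex of $V$ and of summands supported on those components of $\Delta$ over which the fibres are reducible.

\begin{notation}
Let $\G$ be the Grassmannian of lines in $B$, and $\G^\circ$ the open set of lines meeting $\Delta$ transversally at general points. Let $g:\mathcal X\to\G^\circ$ be the family of the $X_L$. Let $\HH$ be the local system with fibre
$$\HH_L=H^1(L,P)=\{\lambda\in H^2(X_L)\mid\lambda\text{ vanishes on the smooth fibres}\}/\Q\ell .$$
It carries the form $\langle\lambda,\mu\rangle=\nu\int_{X_L}\lambda\mu\, m^{n-1}$, where $\nu=n/\int_X\ell^nm^n$.
\end{notation}

The invariant part of $\HH$ is $F$. By the Fujiki formula, $\langle\cdot,\cdot\rangle$ restricts to $(\cdot,\cdot)$ on it. We write $\HH=F\oplus R$ for the orthogonal decomposition. Since $h^{2,0}(X_L)=1$, the summand $R$ has type $(1,1)$ and is negative definite. So its monodromy group $\Gamma$ is finite, and $R^\Gamma=0$.

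We fix a general plane $\Pi\subset B$ and denote by $\Pi^\vee\subset\G$ its dual plane. The finitely many points of $\Delta\cap\Pi$ that are singular, or not general in the sense of (c), are called \emph{special}. The map
\begin{equation}\label{pione}
\pi_1(\Pi^\vee\cap\G^\circ)\longrightarrow\pi_1(\G^\circ)
\end{equation}
is surjective. Indeed, for $n\geq3$, a divisor in the Grassmannian of planes contains a plane through any given line. So the planes containing no line of $\G^\circ$ have codimension at least two, and the claim follows from the homotopy sequences of the two projections of the flag variety.

Let $\Pi\xleftarrow{p}I\xrightarrow{\pi}\Pi^\vee$ be the incidence variety. The Radon transform $R\pi_*p^*$ induces, up to shift, an equivalence between the categories of perverse sheaves modulo constant ones. Its inverse is the transform in the opposite direction \cite{Brylinski}.

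\begin{proposition}\label{radon}
The complex $R\pi_*p^*P[1]$ is the intersection complex of $\HH$ on $\Pi^\vee$. Moreover $IH^2(\Pi^\vee,R)\cong F$ up to a Tate twist.
\end{proposition}
\begin{proof}
Since $H^0(L,P)=0$, the transform is a shifted perverse sheaf. We have to exclude summands with smaller support. The summands of $P|_\Pi$ supported on curves have no global sections, because $F$ contains no Hodge class. So their transforms have no such summand.

Suppose that the transform of the intersection complex of $V$ has one, with support $Y$. Then $V$ is its inverse transform modulo constants, so $Y$ is a curve. If $Y$ is a line, this contradicts Lemma \ref{cone}. Otherwise, the monodromy around the dual curve of $Y$ exchanges two points of a linear section of $Y$. It then has the eigenvalue $-1$, which contradicts (c).

For the last statement, compute $H^3(I,P)$ through both projections. This gives
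$$F\oplus IH^2(\Pi^\vee,R)\cong H^3(\Pi,P)\oplus H^1(\Pi,P)\cong F\oplus F. \qedhere$$
\end{proof}

\section{One-forms on the space of lines}\label{SecForms}

Let $Z_\G\to\G$ and $\rho:Z\to\Pi^\vee$ be smooth projective $\Gamma$-equivariant models of the Galois covers that trivialize $R$. We denote by $h$ the hyperplane class of $\Pi^\vee$, and normalize integrals on $Z$ by $\int h^2=1$. For holomorphic one-forms and two-forms with values in $R_\C$, we use the positive forms
$$(\alpha|\beta)=-i\int\langle\alpha,\bar\beta\rangle\, h\qquad\text{and}\qquad(\alpha|\beta)=-\int\langle\alpha,\bar\beta\rangle .$$

Over these covers, an element of $\HH$ lifts to a cohomology class on the total space of $g$.

\begin{definition}\label{deftheta}
For $a\in H^3(X)$, we define a class $\theta_a$ of degree one, with values in the self-adjoint endomorphisms of $\HH$, by
$$\langle\theta_a\lambda,\mu\rangle=(n-1)\,\nu\, g_*\big(a\,\lambda\,\mu\, m^{n-2}\big).$$
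We write $\theta=\theta_\Theta$, with $\Theta$ as in Proposition \ref{quadratic}.
\end{definition}

This does not depend on the lifts, because $H^1(X_L)=0$ and because $a$, $\lambda$ and $\mu$ vanish on the smooth fibres of $f$. The construction is $\Gamma$-equivariant and is a morphism of mixed Hodge structures. So the entries of $\theta_a$ have weight one and extend to $Z_\G$. The entries of $\theta$ on $\HH^{1,1}$ are holomorphic one-forms. Those between two elements of $F$ are $\Gamma$-invariant, hence zero.

\begin{proposition}\label{forms}
There is a holomorphic two-form $s$ on $Z_\G$, with values in $R_\C$, such that:
\begin{itemize}
\item[(i)] on $\HH^{1,1}$ we have $\theta x=0$ and $\theta\wedge\theta=\pm\big(s\langle x,\cdot\rangle-x\langle s,\cdot\rangle\big)$;
\item[(ii)] $s$ vanishes over the space of lines through a general point of $B$;
\item[(iii)] on $Z$ we have $(s|s)=1$ and $(\theta x'|\theta x')=1$.
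\end{itemize}
\end{proposition}

\subsection{From the cotangent bundle to the base}

Let $\mathcal D$ be the direct image under $f$ of the Dolbeault algebra of $X$. It is a differential graded algebra over $\Omega=\bigoplus\Omega_B^k[-k]$. In the derived category of $\Omega$-modules, the decomposition theorem gives
$$\mathcal D=\bigoplus_i\mathcal G_i,\qquad \mathcal G_i=\gr^F\DR(P_i)[-i],\qquad\mathcal G_0=\Omega ,$$
see \cite{Schnell}. Multiplication by a class $w\in H^k(X,\C)$ has components $w_{i,j}:\mathcal G_i\to\mathcal G_j[k]$. They vanish for $j>i+k$, and for $j=i+k$ they come from morphisms of $\mathscr D$-modules. For $z\in F_\C$, put
$$T=(n-1)\,(m^{n-1})_{1,2n-1}^{-1}(\Theta m^{n-2})_{1,2n-1},\qquad z^\sharp=z_{0,1},\qquad z^\flat=n\,(m^n)_{0,2n}^{-1}(zm^{n-1})_{1,2n}.$$
These operators do not depend on the splitting of the perverse filtration, because $\Theta$ and $z$ vanish on the smooth fibres.

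\begin{lemma}\label{transfer}
We have $Tx^\sharp=0$ and $T^2=\sigma^\sharp x^\flat-x^\sharp\sigma^\flat$.
\end{lemma}
\begin{proof}
Represent $m$ by a closed $(1,1)$-form. Its commutator with $\Lambda$ is a derivation $\iota$ of $\mathcal D$ of bidegree $(-1,1)$, which induces $M_{\bs,m}$ in cohomology. Let $\mathcal D^{\geq k}$ be the forms of holomorphic degree at least $k$, and put $\mathcal F^k=e^{-\iota}\mathcal D^{\geq k}$. This is a multiplicative filtration by $\Omega$-submodules. The automorphism $e^\iota$ identifies $\gr^k_{\mathcal F}$ with $Rf_*\Omega_X^k[-k]$, on which $\Omega$ now acts through $(0,q)$-forms.

We claim that $\bigoplus_{i\leq k}\mathcal G_i\to\mathcal D/\mathcal F^{k+1}$ is an isomorphism. This can be checked on the stalks of the cohomology sheaves. They are graded by the holomorphic degree $r$ and filtered by the perverse degree $i$. On the associated graded space, $m$ and $\sigma$ raise $i$ by $2$ and $1$. Schnell's theorem \cite{Schnell} states that they satisfy hard Lefschetz for $i$ and $r$ respectively, and generate an action of $\mathfrak{sl}_3$. So $\iota$ does not raise $i+r$, and its graded part is the lowering operator of an $\mathfrak{sl}_2$ with weight $r-i$. In any finite-dimensional $\mathfrak{sl}_2$-module, the exponential of this operator maps the part of weight $\geq-d$ isomorphically onto the quotient by the part of weight $>d$. Taking $d=2k-i-r$ proves the claim.

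Thus $\mathcal F$ splits the perverse filtration and gives $\Omega$-linear isomorphisms $\mathcal G_k\cong Rf_*\Omega^k_X[-k]$. In this splitting, if $w\in\mathcal F^{j-i}$, then $w_{i,j}$ is multiplication by the leading term of $e^\iota w$. In cohomology,
$$e^\iota(\sigma+m)=\sigma,\qquad e^\iota\Theta=\Theta,\qquad e^\iota x=x,\qquad e^\iota\sigma=\sigma-m .$$
Replace $m$ by $\sigma+m$ in the definitions of $T$ and $z^\flat$. For one-forms $a$ and $b$, we have the pointwise identities $(n-1)\sigma^{n-2}\Theta a=\sigma^{n-1}\hT a$ and $n\sigma^{n-1}ab=\sigma^n\{a,b\}$, with $\Theta$ represented by a traceless form. So $T$, $x^\sharp$, $\sigma^\sharp$, $x^\flat$ and $\sigma^\flat$ become $\hT$, $x$, $-m$, $\{x,\cdot\}$ and $-\{m,\cdot\}$. The identities of Proposition \ref{quadratic} hold up to homotopies that are linear over the $(0,q)$-forms. This proves the lemma with $\sigma+m$ in place of $m$. We conclude by taking the terms of lowest holomorphic degree.
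\end{proof}

\begin{proof}[Proof of Proposition \ref{forms}]
We pull back Lemma \ref{transfer} to the universal line, which is smooth over $B$, and push it forward to $\G^\circ$. Then $\mathcal G_1$ becomes $\Omega^\bullet_{\G^\circ}\otimes\HH$. Its differential is zero, since the Hodge structure of $\HH$ is constant. By Poincar\'e duality and Definition \ref{deftheta}, $T$ acts on $\HH^{1,1}$ as $\theta$.

For $\lambda\in\HH^{1,1}$ we have $x^\flat\lambda=\langle x,\lambda\rangle\ell$. The class $\sigma^\flat\lambda=\nu f_*(\sigma\lambda m^{n-1})$ is a holomorphic two-form on the universal line, so it comes from a two-form $\langle s,\lambda\rangle$ on the space of lines. It vanishes for $\lambda\in F^{1,1}$. The class $\sigma\ell$ pairs with $\lambda$ to the same form, so it equals $s$. This proves (i), which also shows that $s=\pm\theta\wedge\theta x'$ is holomorphic on $Z_\G$. Assertion (ii) holds because $\sigma$ vanishes on the fibres of $f$.

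For (iii) we use Proposition \ref{radon}, together with the formula $z^\flat z'=(z,z')\ell$ for $z,z'\in F$. On $I$ we have $\ell^3=0$ and $\ell^2h=\ell h^2=1$. So the class $\sigma(\ell-h)\in H^3(I,P)$ is orthogonal to $Fh$, and it is therefore the class of $s$. Hence
$$\int\langle s,\bar s\rangle=\int_I\ell(\ell-h)^2=-1 .$$
A general line of $\Pi^\vee$ corresponds to the blow-up of $\Pi$ in a point. So, by Lemma \ref{transfer},
$$\int\langle\theta x',\theta\bs\rangle\,h=\pm\int_\Pi x'^\flat T^2\bs=\pm\int_\Pi\ell^2=\pm1 .$$
Finally, apply $M_{\bs,x'}\in\mathfrak{so}(F_\C)$ to the relation $\theta_\Theta x=0$. This operator and its conjugate generate an $\mathfrak{sl}_2$ for which $\Theta$ and $\bar\Theta$ span the standard representation. It sends $\Theta$ to $\bar\Theta$ up to a phase, and $x$ to $\bs$. So $\theta\bs$ is the conjugate of $\theta x'$ up to a phase.
\end{proof}

\subsection{An integrable Higgs field}

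Let $F_0$ be the orthogonal complement of $\sigma,\bs,x,x'$ in $F_\R$. It is negative definite, and non-zero because $b_2\geq7$. We give $\widetilde R=R_\R\oplus F_0$ the scalar product $\lambda\cdot\mu=-\langle\lambda,\mu\rangle$. Its complexification is $x^\perp/x$ inside $\HH^{1,1}$. By Proposition \ref{forms} (i), $\theta$ induces on it a symmetric matrix $\psi$ of holomorphic one-forms with
\begin{equation}\label{higgs}
\psi\wedge\psi=0 .
\end{equation}

Let $\Hg$ be the Hodge group of the total cohomology of $X$, of $Z$ and of the finitely many curves in $Z$ used below. It respects cup products and restrictions, commutes with $\Gamma$, and surjects onto the Hodge group of $H^*(X)$. We let it act on matrices entry by entry. The entries of all the $\theta_a$ span a quotient of a sum of copies of $H^3(X)$ and $H^3(X)\otimes F$. This quotient has level one, so $\Hg$ acts on it through spin representations of $\Spin(F)$.

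Fix a unit vector $e\in F_0$ and a real unit vector $e_1\in\langle x,x'\rangle$. Put $\psi_1=\psi$, and let $\psi_2$ be the image of $\psi$ under the Clifford product $e_1e\in\Spin(F^{1,1}_\R)$. It is again holomorphic.

\begin{proposition}\label{index}
\begin{itemize}
\item[(i)] The classes $\psi_1,\psi_2,\bar\psi_1,\bar\psi_2$ anticommute in $H^*(Z,\C)\otimes\End\widetilde R$.
\item[(ii)] We have $(\psi e'|\psi e'')=\frac12\,e'\cdot e''$ for $e',e''\in F_0$. Up to a phase, $\psi_1\psi_2e=s/\sqrt2$.
\item[(iii)] We have $i(\psi_1\bar\psi_1+\psi_2\bar\psi_2)e=h\,e$. In particular, $\psi e$ vanishes on the curves contracted by $\rho$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Consider the algebra $\mathfrak{so}_5$ of $\langle\sigma,\bs,x,x',e\rangle$. The vector $\psi$ has weight $(\frac12,\frac12)$ in a sum of spin representations, so it generates an irreducible one, of dimension four. This module contains $M_{\bs,x'}\psi$, which is a multiple of $\bar\psi$. So it contains all four classes. Its symmetric square is irreducible, and the product vanishes on it by (\ref{higgs}).

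(ii) The map $a\otimes z\mapsto\theta_az$ on $H^3(X)\otimes F$ has values in spin representations, so it factors through Clifford multiplication. Hence the classes $\theta e'$, for unit vectors $e'\in F^{1,1}_\R$, lie in one orbit of $\Spin(F_\R^{1,1})$ and have the same norm. Moreover $\psi_2e=\pm\theta e_1$. Since $\theta x=0$, we have $\theta e_1=\theta x'/\sqrt2$ up to a phase. Now Proposition \ref{forms} gives the second formula and the real part of the first. The imaginary part vanishes by (i).

(iii) The left-hand side is a real $(1,1)$-class $\omega$ with values in $\widetilde R$. The vector $\int\omega h$ is $\Gamma$-invariant, so it lies in $F_0$. By (ii), it equals $e$. By (i) and (ii),
$$\int\omega\cdot\omega=2\,(\psi_1\psi_2e\,|\,\psi_1\psi_2e)=1 .$$
So $\omega-he$ is orthogonal to $h$ and has square zero. It vanishes by the Hodge index theorem. For the last assertion, integrate $e\cdot\omega=h$ over a contracted curve.
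\end{proof}

\section{Diagonalization of the one-forms}\label{SecDiag}

In this section we prove the following theorem.

\begin{theorem}\label{diagonal}
There is an orthogonal decomposition $\widetilde R=\bigoplus R_k$, with summands permuted by $\Gamma$, such that $\psi_1$ and $\psi_2$ act on each $R_k$ by scalar one-forms.
\end{theorem}

The obstruction is a holomorphic one-form $\Xi$, a kind of Massey product of $\psi$, $\bar\psi$ and $\psi$. Section \ref{Lefschetz} shows that such forms are detected on certain curves of $Z$, and Section \ref{local} computes $\psi$ on these curves.

\begin{definition}
A \emph{test curve} $D\subset Z$ is a curve of one of two kinds.
\begin{itemize}
\item It is a connected component of a fibre of $\rho$. Then $\Gamma_D$ denotes its stabilizer.
\item It is irreducible and dominates a branch curve of $\rho$. Then $\Gamma_D$ denotes its inertia group.
\end{itemize}
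Let $R_D\subset R$ be the orthogonal complement of the $\Gamma_D$-invariants. For a class $\xi$ in $H^1(Z)\otimes\End R$ or $H^1(Z)\otimes\End\widetilde R$, let $r_D(\xi)$ be the restriction of its $\End R_D$-block to the normalization of $D$.
\end{definition}

For a test curve of the first kind, $H^1(D)^{\Gamma_D}=0$, because $Z/\Gamma\to\Pi^\vee$ is birational.

\subsection{A Lefschetz lemma}\label{Lefschetz}

Put $\mathcal A=(H^1(Z)\otimes R)^\Gamma$, and let $\mathcal A_0\subset\mathcal A$ be the subspace of classes vanishing on the fibres of $\rho$.

\begin{lemma}\label{FH}
\begin{itemize}
\item[(i)] A class $\xi\in(H^1(Z)\otimes\End R)^\Gamma$ with $r_D(\xi)=0$ for all test curves is zero.
\item[(ii)] The cup product $\mathcal A_0\otimes\mathcal A+\mathcal A\otimes\mathcal A_0\to H^2(Z)\otimes R\otimes R$ is injective.
\end{itemize}
\end{lemma}
\begin{proof}
We give $R$ weight zero. Let $\mathcal R=\tau_{\leq1}(R\rho_*R)^\Gamma$ and $\mathcal S=\tau_{\leq1}(R\rho_*(R\otimes R))^\Gamma$. They are the intersection complexes of $R$ and $R\otimes R$, and they are direct summands of the untruncated complexes.

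We first use Deligne's argument for the Fulton--Hansen theorem \cite{FL}. The open set $O=(\C^3\smallsetminus0)^2/\C^*$ of $\PP^5$ is a $\C^*$-bundle over $\Pi^\vee\times\Pi^\vee$, and the diagonal lifts to a plane in $O$. The pull-back of $\mathcal R\boxtimes\mathcal R$ to $O$ lies in perverse degree $5$, so its direct image to $\PP^5$ lies in perverse degrees $\geq5$. The complement of the plane is a union of three affine sets. By Artin vanishing, restriction from $O$ to the plane is bijective on $H^1$ and injective on $H^2$. Since $H^0(\mathcal R)=0$, we get
\begin{equation}\label{barth}
H^1(\mathcal R\otimes\mathcal R)=0,\qquad \mathcal A\otimes\mathcal A\hookrightarrow H^2(\mathcal R\otimes\mathcal R).
\end{equation}

Let $Q$ be the cone of the cup product $\tau_{\leq1}(\mathcal R\otimes\mathcal R)\to\mathcal S$. This map is injective on cohomology sheaves. The sheaf $\mathcal H^0Q$ has weight zero and is supported on the branch curves, with general stalks $(R_D\otimes R_D)^{\Gamma_D}$. The sheaf $\mathcal H^1Q$ has finite support, with stalks $(H^1(D)\otimes R_D\otimes R_D)^{\Gamma_D}$. So $H^1(Q)$ has weights $\leq1$, and its graded piece of weight one is detected on the normalizations of the test curves.

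By (\ref{barth}), the pure Hodge structure $H^1(\mathcal S)$ injects into $H^1(Q)$. This proves (i). The space in (ii) injects into $H^2(\tau_{\leq1}(\mathcal R\otimes\mathcal R))$. It is pure of weight two, so it meets the image of $H^1(Q)$ trivially.
\end{proof}

\subsection{The one-forms on the test curves}\label{local}

The branch curves of $\rho$ are duals of non-linear components of $\Delta\cap\Pi$, or pencils of lines through special points.

\begin{lemma}\label{tangent}
If $D$ lies over the dual of a non-linear component of $\Delta\cap\Pi$, then $r_D(\psi)$ has values in the complex span of a set of commuting real symmetric endomorphisms.
\end{lemma}
\begin{proof}
Let $L_0$ be simply tangent to $\Delta$ at a general point $b$. By (c), $X_{L_0}$ has transversal Du Val singularities along the components $\Sigma_1,\dots,\Sigma_k$ of $\Sigma_b$. For $L$ near $L_0$, the part of $X_L$ in a tube around $\Sigma_j$ is a bundle of Milnor fibres over $\Sigma_j$. Its cohomology with compact support vanishes below degree two. In degree two it is a subspace $R^{(j)}$ of the Milnor lattice. The Milnor lattice is definite and has no monodromy invariants. So $R_D$ is the orthogonal sum of the $R^{(j)}$.

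Classes in different $R^{(j)}$ have disjoint supports. For $\lambda,\mu\in R^{(j)}$, we integrate first along the Milnor fibres in Definition \ref{deftheta}. This shows that $\langle\theta\lambda,\mu\rangle$ restricts on $D$ to $\langle\lambda,\mu\rangle$ times a fixed multiple of the class $\int_{\Sigma_j}\Theta m^{n-2}$. So $r_D(\psi)$ is scalar on each $R^{(j)}$.
\end{proof}

\begin{lemma}\label{other}
For all other test curves, $r_D(\psi)=0$.
\end{lemma}
\begin{proof}
The curve $D$ lies over a point $[L_0]$, or over the pencil through a special point $b$. We define a subvariety $Y\subset X$ of dimension $n$ as follows.
\begin{itemize}
\item If $L_0\not\subset\Delta$, it is the union of the fibres over $L_0\cap\Delta$.
\item If $L_0\subset\Delta$, it is the union of $\Sigma_{L_0}$ and of the fibres over the special points of $L_0$.
\item In the case of a pencil, it is $X_b$.
\end{itemize}
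Let $\mathcal N$ be a regular neighbourhood of $Y$, made of the preimages of small balls and, in the second case, of a tube around $\Sigma_{L_0}$. Let $\overline O\subset\Pi^\vee$ be a much smaller ball around $[L_0]$, or a thin tube around the pencil with neighbourhoods of finitely many lines removed. Put $O=\overline O\cap\G^\circ$. Let $\mathfrak L$ be the kernel of $\pi_1(O)\to\pi_1(\overline O)$; its image in $\Gamma$ is $\Gamma_D$. We must show that $\theta$ vanishes on $H_1(O,R_D\otimes R_D)$.

\emph{Step 1: localization near $Y$.} The spaces $X_L\smallsetminus\mathcal N$ are connected and form a locally trivial family over all of $\overline O$. So each $t\in\mathfrak L$ has a variation map
$$\operatorname{var}_t:H^2(X_L)\longrightarrow H^2(X_L,X_L\smallsetminus\mathcal N).$$
We view $R$ as the non-invariant part of $H^2(X_L)$. Let $\mathcal V$ be the local system on $O$ spanned by the $\operatorname{var}_t(\lambda)$ with $\lambda\in R_D$. It maps onto $R_D$. On the relative cohomology, $t-1$ factors through $\operatorname{var}_t$. So $\mathfrak L$ acts trivially on the kernel of $\mathcal V\to R_D$, and has no coinvariants on $\mathcal V$. It follows that
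$$H_1(O,\mathcal V\otimes\mathcal V)\longrightarrow H_1(O,R_D\otimes R_D)$$
is surjective.

The relative cohomology vanishes in degrees $0$ and $1$, so $\mathcal V[-2]$ maps canonically to the complex on $O$ that computes it. By cup product and Poincar\'e duality, a class in $H_1(O,\mathcal V\otimes\mathcal V)$ thus gives a cycle
$$\gamma\in H_{2n-1}(\mathcal N)=H_{2n-1}(Y).$$
The value of $\theta$ on this class is a multiple of $\int_\gamma\Theta m^{n-2}$.

\emph{Step 2: invariance of $\gamma$.} For each component $N$ of $Y$, choose a smooth dense open subset $N^\circ$ disjoint from the other components, and $G_b$-stable if $N\subset X_b$. Then $H_{2n-1}(Y)$ injects into $\bigoplus H^1(N^\circ)$. We claim that, for $N\subset X_b$, the component $\gamma_N\in H^1(N^\circ)$ vanishes on the orbits of $G_b$.

A circle in $G_b$ acts over a slightly larger ball $\mathbb B$ around $b$, and we may assume that it preserves $\mathcal N$ there. It defines a derivation $\partial$ of degree $-1$ on the cohomology of the pairs $(X_{L\cap\mathbb B},X_{L\cap\mathbb B}\smallsetminus\mathcal N)$. A class $\lambda\in\mathcal V$ vanishes on the smooth fibres of $f$, so the image of $\partial\lambda$ in $H^1(X_{L\cap\mathbb B})$ is zero. Thus $\partial$ maps $\mathcal V$ to the constant sheaf $\widetilde H^0(X_{L\cap\mathbb B}\smallsetminus\mathcal N)$, and it vanishes because $\mathcal V$ has no coinvariants. The pairs have no $H^0$, so $\partial$ vanishes on $\mathcal V[-2]$ in the derived category. By the Leibniz rule, it vanishes on the products. So the Borel--Moore cycle swept out by $\gamma$ in $N^\circ$ is zero. Its multiplicity is the value of $\gamma_N$ on a circle orbit, and the claim follows.

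\emph{Step 3: Hodge theory.} The cycles satisfying the claim form a mixed Hodge substructure of $H_{2n-1}(Y)$. Since $\Pi$ is general, (d) allows us to apply Lemma \ref{components}. By Lemmas \ref{hyperplane} and \ref{components}, the simple subquotients of this substructure have dimension at most two. By (\ref{big}), its image in $H_3(X)$ under cap product with $m^{n-2}$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{diagonal}}

The $(1,1)$-form $\psi\wedge\bar\psi+\bar\psi\wedge\psi$ is real and skew-symmetric, and it is exact by Proposition \ref{index} (i). So it equals $i\partial\bar\partial\varphi$ for an equivariant function $\varphi$ with values in real skew-symmetric matrices. We will show that $\varphi$ is constant.

\emph{Step 1: the form $\Xi$.} By (\ref{higgs}), we have $\partial\bar\partial(\varphi\psi-\psi\varphi)=0$. By the $\partial\bar\partial$-lemma, there is a function $\chi$ such that
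$$\Xi=\varphi\psi-\psi\varphi-\partial\chi$$
is holomorphic. It is equivariant and symmetric. By (\ref{higgs}) again, the holomorphic form $\psi\wedge\Xi+\Xi\wedge\psi$ is $\partial$-exact, hence zero. Stokes' formula gives
\begin{equation}\label{bochner}
\int\tr(\Xi\wedge\bar\psi)\,h=\int\tr(\varphi\, i\partial\bar\partial\varphi)\,h=\sum_{j,k}\int i\,\partial\varphi_{jk}\wedge\bar\partial\varphi_{jk}\,h .
\end{equation}
Here $h$ is represented by the Fubini--Study form. So (\ref{bochner}) is real, and it vanishes only if $\varphi$ is constant.

\emph{Step 2: $\Xi$ on the test curves.} We use blocks for the decomposition $\widetilde R=R_{D,\R}\oplus\widetilde R^{\Gamma_D}$.

Let $D$ be of the first kind. Then $\psi|_D$ is off-diagonal, by Lemma \ref{other} and because $H^1(D)^{\Gamma_D}=0$. So the off-diagonal part of $\varphi|_D$ is harmonic, hence constant. Being $\Gamma_D$-invariant, it is zero. Therefore $r_D(\Xi)=0$.

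Let $D$ be of the second kind. Then $\psi|_D$ and $\varphi|_D$ are block diagonal. By Lemmas \ref{tangent} and \ref{other}, the $R_D$-block of $\varphi|_D$ is harmonic, so it is a constant real matrix $\varphi_D$. Therefore $r_D(\Xi)=\varphi_D\,r_D(\psi)-r_D(\psi)\,\varphi_D$.

\emph{Step 3: vanishing.} The classes $\psi$ and $\bar\psi$ span the standard representation of an $\SL_2$ in $\Spin(F_\C)$. Choose an element of $\Hg(\C)$ sending $\bar\psi$ to $\psi$ and $\psi$ to $-\bar\psi$, and let $\tau$ be its composition with complex conjugation. Then $\tau$ is antilinear, $\tau\psi=\psi$ and $\tau\bar\psi=-\bar\psi$. Put $\xi=\Xi-\tau\Xi$. By Steps 1 and 2,
$$r_D(\xi)=0\ \text{ for all } D,\qquad\psi\xi+\xi\psi=0,\qquad\int\tr(\xi\bar\psi)\,h=2\int\tr(\Xi\bar\psi)\,h .$$
The $\End R$-block of $\xi$ vanishes by Lemma \ref{FH} (i). Its $\End F_0$-block is $\Gamma$-invariant, so it vanishes too. Let $(e_k)$ be an orthonormal basis of $F_0$, and put $\eta_k=\psi e_k$ and $\xi_k=\xi e_k$. By Proposition \ref{index} (iii), the $\eta_k$ lie in $\mathcal A_0\otimes\C$. We apply Lemma \ref{FH} (ii) to the $\End R$-block of $\psi\xi+\xi\psi$ and get
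$$\sum_k\big(\eta_k\otimes\xi_k+\xi_k\otimes\eta_k\big)=0 .$$
The $\eta_k$ are orthogonal and non-zero by Proposition \ref{index} (ii). Pairing both factors with $\bar\eta_k$ gives $\int\xi_k\cdot\bar\eta_k\,h=0$. So (\ref{bochner}) vanishes, and $\varphi$ is constant.

\emph{Step 4: conclusion.} We now have $\psi\wedge\bar\psi+\bar\psi\wedge\psi=0$ as forms. Write $\psi=\sum\omega_jA_j$ with linearly independent holomorphic forms $\omega_j$ and constant symmetric matrices $A_j$. The forms $\omega_j\wedge\bar\omega_k$ are linearly independent, so $A_j$ commutes with $\bar A_k$ for all $j$ and $k$. The span of the $A_j$ does not change when $\psi$ is moved by $\Hg(\C)$. So it is the same for $\psi$, $\bar\psi$ and $\psi_2$. It is therefore spanned by commuting real symmetric matrices. It is stable under $\Gamma$, and its common eigenspaces give the decomposition. \qed

\section{Proof of Theorem \ref{main}}\label{SecProof}

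We first construct the abelian surface. We then identify the smooth fibres of $f$, and finally the fibration itself.

\subsection{The abelian surface}

\begin{theorem}\label{surface}
We have $b_2(X)=7$. There are a very general polarized abelian surface $(A,H)$ with $H^2=2n+2$ and an isomorphism $B\cong|H|$, $b\mapsto C_b$, such that $V$ is the variation of Hodge structure $H^1(C_b)/H^1(A)$. If the general curve over a component of the discriminant of $|H|$ is reducible, then so is the general fibre of $f$ over it.
\end{theorem}
\begin{proof}
Since $\psi_1\psi_2e\neq0$, there is a summand $R_1$ in Theorem \ref{diagonal} on which $e$ has a non-zero projection, and whose eigenforms satisfy $\zeta_1\wedge\zeta_2\neq0$. Let $\Gamma_1$ be the stabilizer of $R_1$, and let $S$ be a resolution of $Z/\Gamma_1$. The forms $\zeta_1$ and $\zeta_2$ descend to $S$. The translates of the projection of $e$ are linearly independent, so
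\begin{equation}\label{perm}
\Q[\Gamma/\Gamma_1]\ \text{ is a direct summand of }\ \Q\oplus R .
\end{equation}
By Proposition \ref{radon}, the transcendental part of $H^2(S)$ is therefore $F$, and $p_g(S)=1$.

The surface $S$ has maximal Albanese dimension, so $\chi(\mathcal O_S)=2-q(S)\geq0$. Hence $q(S)=2$ and $\chi(\mathcal O_S)=0$. The abelian surface $A=\Alb(S)$ is simple, because $H^1(S)$ is a spin representation of $\Spin(F)$. So $S$ is not covered by elliptic curves, and it is birational to $A$ by the classification of surfaces. Since $F\subset H^2(A)$, we get $\dim F=5$. Thus $A$ has Picard number one, and its period is very general.

Proposition \ref{index} (iii) gives $h=i(\zeta_1\bar\zeta_1+\zeta_2\bar\zeta_2)$ on $S$. So the map $S\to\Pi^\vee$ factors through a finite map $A\to\Pi^\vee$. It is defined by a base point free net $(C_b)_{b\in\Pi}$ in an ample linear system $|H|$.

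We apply the inverse Radon transform to (\ref{perm}). It shows that the non-constant summands in the decomposition theorem for this net are summands of $P|_\Pi$. As $V$ is simple, it equals $H^1(C_b)/H^1(A)$ over $\Pi$. So $C_b$ has genus $n+2$, and $H^2=2n+2$. The summands supported on curves give the last assertion of the theorem.

It remains to pass from $\Pi$ to $B$. By (\ref{pione}), the decomposition of Theorem \ref{diagonal} holds on $Z_\G$, and $A$ is also the Albanese variety of $Z_\G/\Gamma_1$. The form $\zeta_1\wedge\zeta_2$ is a component of $s$. By Proposition \ref{forms} (ii), the part of $Z_\G/\Gamma_1$ over the lines through a general point $b$ maps onto a curve in $A$. So $C_b$ does not depend on the plane through $b$. We obtain a rational map $B\dashrightarrow|H|\cong\PP^n$. It is linear, since it is so on general planes. By the Lefschetz theorem, the identification of $V$ extends to $B$. By Lemma \ref{cone}, the linear map has no base point, so it is an isomorphism.
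\end{proof}

\subsection{The integral structure}

Let $V_H=\ker\big(H_1(C_b,\Z)\to H_1(A,\Z)\big)$. It is generated by the vanishing cycles of the curves in $|H|$. It is the lattice of the abelian scheme
$$\mathcal K^0=\ker\big(\operatorname{Pic}^0(C_b)\to A\big)$$
over a dense open subset of $B$. We view $V_\Z$ as a second lattice in $V_H\otimes\Q$.

\begin{lemma}\label{lattice}
The lattices $V_\Z$ and $V_H$ are proportional.
\end{lemma}
\begin{proof}
Assume first that $H$ is not of type $(2,2)$. Then the discriminant of $|H|$ is irreducible, and its general member has one node. For $n\geq4$, this holds because $H$ is very ample by Reider's theorem. For type $(1,3)$, it is proved in \cite{LS}. For type $(1,4)$, it holds because $|H|$ maps $A$ birationally onto an octic and is an immersion outside finitely many pinch points \cite{BLS}.

So the local monodromies of $V$ are conjugate transvections, and the general singular fibres of $f$ are of type $A_1$. By Lemma \ref{sections}, each of the two lattices is generated by the orbit of a vector in the image of $t-1$. They are therefore proportional.

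Now let $H$ be of type $(2,2)$. The discriminant consists of a Kummer quartic and sixteen planes. The quartic parametrizes sums of two theta divisors; its vanishing cycles $\varepsilon$ are conjugate up to sign, with monodromy $t=1+2\varepsilon\otimes\varepsilon$. The planes parametrize curves with one node; they have vanishing cycles $\varepsilon'$ and monodromy $t'=1+\varepsilon'\otimes\varepsilon'$. Each plane touches the quartic along a conic of curves with a tacnode. So each $\varepsilon'$ has intersection number $\pm1$ with some $\varepsilon$.

We scale $V_\Z$ so that the $\varepsilon$ are primitive in it. Then $\varepsilon'=\pm(t'-1)\varepsilon$ lies in $V_\Z$. By Theorem \ref{surface}, the fibres of $f$ over the quartic have $k\geq2$ components. If $\varepsilon'/d\in V_\Z$, then $(t-1)\varepsilon'/d=\pm2\varepsilon/d$ lies in $k\Z\varepsilon$ by (c), so $d=\pm1$. Hence the two lattices have the same vanishing cycles, and they are equal by Lemma \ref{sections}.
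\end{proof}

\subsection{The torsor}

By Lemma \ref{lattice}, $X$ is a $\mathcal K^0$-torsor over a dense open subset of $B$. Other torsors are the families $\mathcal K^d$ of divisor classes of degree $d$ on $C_b$ whose sum in $A$ is zero.

\begin{lemma}\label{torsor}
The variety $X$ is birational to $\mathcal K^d$ for some $d$.
\end{lemma}
\begin{proof}
A general line $L$ is a pencil with base points $p_1,\dots,p_{2n+2}$. Up to isogeny, $\operatorname{Pic}^0(C_b)$ is the product of $\mathcal K^0$ and $\operatorname{Pic}^0(A)$. Let $w_i\in\mathcal K^0(L)\otimes\Q$ be the projection of $p_i-\frac1{2n+2}\sum_j p_j$. Every section of $\operatorname{Pic}^0(C_b)$ over $L$ comes from a line bundle on the blow-up of $A$ at the $p_i$. As $A$ has Picard number one, the image of $\mathcal K^0(L)$ in $\mathcal K^0(L)\otimes\Q$ is contained in the lattice $\mathcal W$ spanned by the $w_i$.

There are $2n+2$ distinct $w_i$, except in type $(2,2)$, where opposite points have the same image and there are four. The monodromy permutes them through the full symmetric group. So $\mathcal W$ is a weight lattice of type $A$ and of rank at least three. In particular, the rational sections of $\mathcal K^0$ over $B$ are torsion.

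A torsor $\mathcal T$ has a map $\phi:\mathcal T\to\mathcal K^0$ compatible with multiplication by some integer $r>0$. We define the \emph{weight} of a section $y\in\mathcal T(L)$ as $\phi(y)/r\in\mathcal W\otimes\Q$. It does not depend on $\phi$. It is additive and compatible with monodromy.

By Lemma \ref{sections}, $X$ has a section over $L$, of some weight $w$. For every transposition $t$, the vector $tw-w$ is the weight of a section of $\mathcal K^0$, so it lies in $\mathcal W$. Roots are primitive in $\mathcal W$, so $w=\sum d_iw_i$ with integers $d_i$. Put $d=\sum d_i$. The divisor $\sum d_ip_i$, corrected by an element of $\operatorname{Pic}^0(A)$, is a section of $\mathcal K^d$ of weight $w$.

So the difference of the torsors $X$ and $\mathcal K^d$ has a section of weight zero over $L$. This section lies in the preimage under $\phi$ of a finite torsion subgroup. That preimage is a finite \'etale cover of an open subset of $B$. It has a section over a general line, so it has a section by the Lefschetz theorem. Hence the difference is trivial.
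\end{proof}

\subsection{Conclusion}

The variety $\mathcal K^d$ is an open subset of the Albanese fibre $K_A(v)$ of the moduli space of semistable sheaves on $A$ with Mukai vector $v=(0,H,\chi)$. Here $v^2=2n+2$, and we may assume $\chi\neq0$ after a twist by $H$.

Suppose that $v=kv_0$ with $v_0$ primitive and $k\geq2$. If $k=v_0^2=2$, then $K_A(v)$ is birational to an O'Grady sixfold, which has $b_2=8$. This contradicts Theorem \ref{surface}. In all other cases, $K_A(v)$ is a singular symplectic variety with terminal singularities \cite{KLS,PR}. It is then isomorphic to $X$ in codimension one. It is $\Q$-factorial, because its Picard number is at least two and that of $X$ is two. But a $\Q$-factorial terminal projective symplectic variety that is birational to a smooth one is itself smooth \cite{Namikawa}. This is again a contradiction.

So $v$ is primitive, and $K_A(v)$ is an IHS manifold deformation equivalent to $K_n(A)$ \cite{Yoshioka}. Birational IHS manifolds are deformation equivalent \cite{Huybrechts}. This proves Theorem \ref{main}. \qed

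\end{document}
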